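\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{palatino}

\newtheorem*{thm*}{Theorem}
\newenvironment{step}[1]{\par\medskip\noindent\textbf{(#1)}\ \itshape}{\par\medskip}

\newcommand{\Z}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\CP}{\mathbb{CP}}

\begin{document}

\title{Simple C$^*$-algebras need not have $\Z$-stable subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct unital simple infinite-dimensional ASH algebras whose stabilizations contain no nonzero $\Z$-stable C$^*$-algebra. They realize the $\mathrm{K}$-groups and traces of every unital stably finite classifiable algebra, and can have stable rank two, real rank one and arbitrarily small radius of comparison. With faster dimension growth, any given separable C$^*$-algebra without finite-dimensional representations can be excluded from all of their matrix algebras.
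\end{abstract}

\maketitle

The Jiang-Su algebra $\Z$ (\cite{js}) sits unitally in every classifiable C$^*$-algebra. Here \emph{classifiable} means unital, simple, separable, nuclear, $\Z$-stable and satisfying the UCT. Such an algebra is determined by its $\mathrm{K}$-groups, the class of its unit, its tracial simplex, and the pairing of traces with $\mathrm{K}_0$ (see \cite{cgstw}). Copies of $\Z$ are also found well outside this class: a unital simple infinite-dimensional C$^*$-algebra contains $\Z$ unitally if it has real rank zero (G. A. Elliott and M. R{\o}rdam, \cite[Corollary 3.5]{er}) or stable rank one (X. Fu, \cite[Theorem C]{fu}). Some hypothesis is needed, since M. Dadarlat, I. Hirshberg, A. S. Toms and W. Winter found a unital simple infinite-dimensional AH algebra with no unital copy of $\Z$ (\cite{dhtw}). L. Robert and R{\o}rdam explained this by poor divisibility of the unit in the Cuntz semigroup, and their examples show that $\Z$ may be replaced in this statement by any given unital C$^*$-algebra without characters (\cite{rr}). These counterexamples concern unital maps. One may still ask whether $\Z$ can always be found in a corner or a matrix algebra, and whether an embedding is forced by suitable $\mathrm{K}$-groups and traces, or by a small radius of comparison $\rc(A)$ (compare \cite[Problem LXV]{stw}). We show that none of this is so.

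\begin{thm*}
Let $C$ be a classifiable C$^*$-algebra with a tracial state, and let $0<r\leq\infty$. There is a unital simple infinite-dimensional ASH algebra $A$ with $A\otimes\Z\cong C$ and $\rc(A)=r$ which has the following properties.
\begin{enumerate}
\item[(i)] $A\otimes\K$ has no nonzero $\Z$-stable C$^*$-subalgebra. In fact, no nonzero C$^*$-subalgebra of $A\otimes\K$ has an almost divisible Cuntz semigroup.
\item[(ii)] If $r<1$, then $A$ has stable rank two and real rank one.
\item[(iii)] If $r=\infty$ and $B$ is any given separable C$^*$-algebra without nonzero finite-dimensional representations, then $A$ can be chosen so that every $*$-homomorphism $B\to\M_N(A^{\otimes k})$ is zero, for all $N,k\geq1$.
\end{enumerate}
If the condition $A\otimes\Z\cong C$ is dropped, then $A$ can be taken to be an AH algebra with a unique tracial state.
\end{thm*}

Thus not even the cone over $\Z$ embeds into $A\otimes\K$. For $C=\Z$ we obtain a unital simple subalgebra of $\Z$ which has the Elliott invariant of $\Z$ and contains no copy of $\Z$. For general $C$ we make no claim about the order on $\mathrm{K}_0(A)$.

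The ranges in the theorem cannot be enlarged. If $C$ has no trace, then some $\M_N(A)$ is properly infinite, and so contains $\mathcal{O}_\infty\cong\mathcal{O}_\infty\otimes\Z$. If $r=0$, then $A$ is pure by \cite[Corollary 2.5]{thiel}, and hence $\Z$-stable by \cite{winter}. Neither rank in (ii) can be lowered, by the embedding theorems quoted above. In (iii) the absence of finite-dimensional representations is plainly necessary, and the infinite tensor power of $A$ is $\Z$-stable by \cite[Theorem 1.1]{dt}.

We first isolate an obstruction, and then build it into algebras with prescribed invariant. The obstruction combines two known ideas. One is J. Villadsen's use of twisted point evaluations and Euler classes (\cite{vil}; see \cite{eln} for a recent application to generators). The other is the passage from divisibility to comparison in a tensor product, which comes from \cite[Lemma 4.3]{ror} and underlies \cite{dhtw} and \cite{rr}. We apply these ideas to elements of small trace, for which arbitrarily slow linear dimension growth suffices.

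We write $\T(A)$ for the tracial states of $A$, extend them to matrices without normalizing, and put $d_\tau(a)=\lim_n\tau(a^{1/n})$. For the algebras considered here, $\rc(A)$ is the infimum of those $s>0$ such that $a\precsim b$ whenever $a,b\in\M_\infty(A)_+$ satisfy $d_\tau(a)+s<d_\tau(b)$ for all $\tau\in\T(A)$. A Cuntz semigroup is \emph{almost divisible} if for all $u'\ll u$ and $m\in\mathbb{N}$ there is $x$ with $mx\leq u$ and $u'\leq(m+1)x$. This holds for every $\Z$-stable C$^*$-algebra (see \cite[Lemma 4.2]{ror} and \cite[Section 7.3]{apt}). We use two standard facts about a simple unital algebra $A=\overline{\bigcup A_i}$, where the $A_i$ are increasing unital subalgebras. A nonzero element of $\M_N(A_i)$ is full in $\M_N(A_j)$ for large $j$. If $g\in\M_N(A_i)_+$ and $\tau(g)<\delta$ for all $\tau\in\T(A)$, then the same holds for all $\tau\in\T(A_j)$ when $j$ is large.

Vector bundles are complex and Hermitian, $\theta$ is the trivial line bundle, $nV$ is the direct sum of $n$ copies of $V$, and $e(V)$ is the rational Euler class. Pullbacks along coordinate projections are suppressed. Over a finite complex $X$, a bundle $V$ embeds in a bundle $W$ whenever $\operatorname{rank}W-\operatorname{rank}V\geq\frac12\dim X$. A \emph{family} of a unital C$^*$-algebra over $X$ is a unital $*$-homomorphism $\rho$ into the C$^*$-algebra $\End(E)$ of endomorphisms of a bundle $E$ over $X$. Finite-dimensional representations are viewed as constant families. We write $\rho\otimes V$ for the family $x\mapsto\rho(x)\otimes1$ on $E\otimes V$, and $n\rho$ for $\rho\otimes n\theta$.

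\bigskip

Let $A=\overline{\bigcup A_i}$ be simple and unital, as above. Let $Y_1$ be a compact space, put $Y_j=Y_{j-1}\times\CP^{d_j}$ for $j\geq2$, and let $H_j$ be the tautological line bundle on $\CP^{d_j}$. Assume that each $A_i$ has a family $\rho_i$ over $Y_i$, on a bundle of rank $R_i$, that $R_i\to\infty$, and that
\begin{equation}\label{twist}
\rho_{i+1}|_{A_i}\cong\rho_i\oplus\big((s_i\rho_i\oplus\pi_i)\otimes L_{i+1}\big).
\end{equation}
Here $s_i\geq0$ is an integer, $\pi_i$ is a finite-dimensional representation of $A_i$, and $L_{i+1}$ is a positive tensor power of $H_{i+1}$.

Fix $i$ and $y\in Y_i$, and for $j\geq i$ consider the slice
\[
S_j=\{y\}\times\CP^{d_{i+1}}\times\cdots\times\CP^{d_j}\subseteq Y_j .
\]
Induction on $j>i$ shows that, over $S_j$,
\begin{equation}\label{slice}
\rho_j|_{A_i}\cong\rho_{j-1}|_{A_i}\oplus\bigoplus_\alpha\kappa_{j,\alpha}\otimes L_{j,\alpha},
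\end{equation}
where the $\kappa_{j,\alpha}$ are finite-dimensional representations of $A_i$, and each $L_{j,\alpha}$ is a tensor product of nonnegative powers of $H_{i+1},\dots,H_j$ in which $H_j$ occurs. Statements (A) and (B) below use only \eqref{slice}. In both, $a,b\in\M_N(A_i)_+$, we assume that $\rho_i(a)(y)\neq0$, and $w_j$ denotes the rank of $\rho_j(b)$ on $S_j$, which is constant by \eqref{slice}.

\begin{step}{A}
Let $F$ be a bundle of rank $k\geq1$ over a finite complex $X$, given by a projection $p_F$. Suppose that $e(F)^{w_i}\neq0$, where $e(F)^0=1$, and that $kw_j\leq d_j$ for all $j>i$. Then $[1\otimes a]\not\leq[p_F\otimes b]$ in $\Cu(\mathrm{C}(X)\otimes A)$.
\end{step}

Suppose otherwise, and choose $\delta>0$ with $\rho_i((a-\delta)_+)(y)\neq0$. Then $1\otimes(a-\delta)_+\precsim p_F\otimes b$ over $\mathrm{C}(X)\otimes A_l$ for some $l>i$. Apply $\mathrm{id}\otimes\rho_l$ and restrict to $X\times S_l$. By \eqref{slice}, the left side dominates a trivial rank one projection. The right side is Cuntz equivalent to the projection onto $F\otimes V$, where $V=w_i\theta\oplus\bigoplus_\beta L_\beta$ and exactly $w_j-w_{j-1}$ of the line bundles $L_\beta$ are of the form $L_{j,\alpha}$. Hence $F\otimes V$ has a nowhere vanishing section, and
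\[
0=e(F\otimes V)=e(F)^{w_i}\prod_\beta e(F\otimes L_\beta).
\]
The K\"unneth component of this class in $H^{2kw_i}(X;\mathbb{Q})\otimes H^*(S_l;\mathbb{Q})$ is $e(F)^{w_i}\otimes\prod_\beta e(L_\beta)^k$. The second factor is a polynomial with nonnegative coefficients in the classes $h_j=e(H_j)$, and the monomial $\prod_{j=i+1}^l h_j^{k(w_j-w_{j-1})}$ occurs in it. The only relations in $H^*(S_l;\mathbb{Q})$ are $h_j^{d_j+1}=0$, so this factor is nonzero. This contradiction proves (A).

\begin{step}{B}
Let $m,n\geq1$ satisfy $m>2w_i$ and $2nw_j\leq d_j$ for all $j>i$. Then there are no $x_1,\dots,x_n\in\Cu(A)$ such that $mx_s\leq[b]$ for each $s$ and $[a]\leq(m+1)(x_1+\cdots+x_n)$.
\end{step}

Indeed, let $X=(\CP^{m-1})^n$, let $G_s$ be the tautological bundle of the $s^{\mathrm{th}}$ factor, and put $F=2G_1\oplus\cdots\oplus2G_n$. Then $e(F)^{w_i}\neq0$, since $2w_i\leq m-1$. Over $\CP^{m-1}$ the bundle $(m+1)\theta$ embeds in $2mG_s$. If the $x_s$ existed, we would have
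\[
[1\otimes a]\leq\sum_s[(m+1)\theta]\otimes x_s\leq\sum_s[2G_s]\otimes mx_s\leq[p_F\otimes b],
\]
contrary to (A). From (B) we derive the two non-embedding statements.

\begin{step}{C}
If there is $\epsilon>0$ with $d_j\geq\epsilon R_j$ for all $j\geq2$, then no nonzero C$^*$-subalgebra of $A\otimes\K$ has an almost divisible Cuntz semigroup.
\end{step}

Suppose that $D$ is such a subalgebra. We use the same letter for an element of $\Cu(D)$ and its image in $\Cu(A)$; nonzero elements have nonzero images. Choose $0\neq u'\ll u\ll u''$ in $\Cu(D)$. Then $u\leq N_0[1_A]$ for some $N_0$. Take an integer $K>2N_0/\epsilon$ and $v\in\Cu(D)$ with $Kv\leq u$ and $u'\leq(K+1)v$. Then $v\neq0$, and $d_\tau(v)<\epsilon/2$ for all $\tau\in\T(A)$. Choose $0\neq v_0\ll v_1\ll v$ in $\Cu(D)$. Approximating representatives of $v_0$ and $v$ and cutting down, we find $i$, $N$, $\delta>0$ and $a,c\in\M_N(A_i)_+$ with
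\[
0\neq[a]\leq v_0,\qquad v_1\leq[(c-\delta)_+],\qquad[c]\leq v .
\]
Put $b=(c-\delta)_+$ and $g=\min(c/\delta,1)$. Then $gb=b$, and $\tau(g)<\epsilon/2$ on $\T(A)$. After increasing $i$, we may assume that this inequality holds on $\T(A_i)$ and that $a$ is full in $\M_N(A_i)$. For any $y\in Y_i$ we then have $\rho_i(a)(y)\neq0$. The normalized trace of a fibre of $\rho_j$ restricts to a tracial state of $A_i$, so $w_j\leq\epsilon R_j/2\leq d_j/2$ for all $j>i$. Now let $m=2w_i+1$. Almost divisibility gives $x$ with $mx\leq v_1\leq[b]$ and $[a]\leq v_0\leq(m+1)x$. This contradicts (B) with $n=1$.

\begin{step}{D}
Let $B$ be separable and without nonzero finite-dimensional representations. There is a function $\Delta_B:\mathbb{N}\to\mathbb{N}$, depending only on $B$ and satisfying $\Delta_B(R)\geq R^R$, such that if $d_j\geq\Delta_B(R_j)$ for all $j\geq2$, then every $*$-homomorphism $B\to\M_N(A^{\otimes k})$ is zero.
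\end{step}

Let $h\in B$ be strictly positive, and let $m\in\mathbb{N}$. If $\pi$ is an irreducible representation of $B$, then Glimm's lemma (\cite[Proposition 3.10]{rr}) gives a nonzero $*$-homomorphism from the cone over $\M_m$ to $\pi(B)$. It lifts to $B$, because this cone is projective (\cite{loring}). Hence the elements $g\in B_+$ with $m[g]\leq[h]$ generate $B$ as a closed ideal. It follows that there are $n(m)\geq1$ and $x_1,\dots,x_{n(m)}\in\Cu(B)$ with
\begin{equation}\label{weak}
mx_s\leq[h]\ \text{ for each } s,\qquad[(h-1/m)_+]\leq x_1+\cdots+x_{n(m)} .
\end{equation}
By adding zero terms we make $n(m)$ nondecreasing in $m$. Set $\Delta_B(R)=R^R\,n(R^R)$.

The algebra $A^{\otimes k}$ is simple. The fibrewise tensor powers $\rho_i^{\otimes k}$ are families of $A_i^{\otimes k}$ over $Y_i$, of rank $R_i^k$, and they again satisfy \eqref{slice}. So (B) applies to them. Suppose that $\phi:B\to\M_N(A^{\otimes k})$ is nonzero. Choose $m_0$, $i$ and a nonzero $a\in\M_N(A_i^{\otimes k})_+$ with $a\precsim\phi((h-1/m_0)_+)$. Increase $i$ until $a$ is full and $R_j^{R_j}>\max(m_0,2NR_j^k)$ for all $j\geq i$. Let $b$ be the unit of $\M_N(A_i^{\otimes k})$, so that $w_j=NR_j^k$, and let $m=R_i^{R_i}$. Then $m>2w_i$, and $2n(m)w_j\leq\Delta_B(R_j)\leq d_j$ for $j>i$. The images of the elements in \eqref{weak} now contradict (B).

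\bigskip

We turn to the algebra $C$. A \emph{cell complex}, in the sense of \cite{enst}, is a C$^*$-algebra obtained from a finite-dimensional one by finitely many pullbacks
\[
D\ \rightsquigarrow\ D\oplus_{\mathrm{C}(\mathrm{S}^{m-1},\M_k)}\mathrm{C}(\mathrm{D}^m,\M_k)
\]
along unital maps. We speak of a cell of dimension $m$ and size $k$; the initial matrix summands are cells of dimension zero. Each point $x$ of a closed cell gives a representation $\mathrm{ev}_x$, and every irreducible representation is equivalent to one of these. The last cell gives an ideal isomorphic to $\mathrm{C}_0(\mathbb{R}^m,\M_k)$. Direct sums and tensor products of cell complexes are cell complexes, and so is $\End(E)$ for a bundle $E$ over a finite complex.

By Elliott's range theorem (\cite{ell}), in the form given in \cite[Theorem 13.50]{gln}, the invariant of $C$ is that of a simple limit of cell complexes $P_l$ with unital injective connecting maps. (The building blocks are also described in \cite[Section 2.1]{li}. They are obtained by attaching intervals to homogeneous algebras over finite complexes.) Write $\Z$ as the closure of an increasing union of prime dimension drop algebras $Z_{p_l,q_l}$, with $p_l,q_l\to\infty$. By classification we may assume that
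\[
C=\overline{\bigcup C_l},\qquad C_l=P_l\otimes Z_{p_l,q_l}.
\]
Letting $p_l$ and $q_l$ grow quickly, we arrange that the largest ratio of dimension to size among the cells of $C_l$ tends to zero.

From now on, representations are unital and finite-dimensional. We write $\sigma\simeq\sigma'$ if two of them are joined by a path of representations, up to unitary equivalence. Let $\Gamma_l$ be the Grothendieck group of the monoid of such homotopy classes for $C_l$, tensored with $\mathbb{Q}$. It is spanned by one class for each cell, and so is finite-dimensional. The images of the restriction maps $\Gamma_{l'}\to\Gamma_l$ therefore stabilize as $l'\to\infty$. Call a representation of $C_l$ \emph{admissible} if its class lies in the stable image.

\begin{step}{E}
Given finitely many admissible representations $\sigma_s$ of $C_l$ and $l'>l$, there are an integer $\nu\geq1$ and admissible representations $\sigma_s^+$ and $\sigma^-\neq0$ of $C_{l'}$ such that $\nu\sigma_s\oplus\sigma^-|_{C_l}\simeq\sigma_s^+|_{C_l}$ for every $s$.
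\end{step}

To see this, choose $l''>l'$ so that every representation of $C_{l''}$ has admissible restriction to $C_{l'}$. The class of $\sigma_s$ comes from $\Gamma_{l''}$. So there are $\nu$, representations $\alpha_s,\beta_s$ of $C_{l''}$ and representations $\omega_s$ of $C_l$ with
\[
\nu\sigma_s\oplus\alpha_s|_{C_l}\oplus\omega_s\simeq\beta_s|_{C_l}\oplus\omega_s .
\]
Since pure states extend and $C_{l''}$ is subhomogeneous, $\omega_s$ is a summand of the restriction of a representation of $C_{l''}$. Adding the complementary summand to both sides, we absorb $\omega_s$ into $\alpha_s$ and $\beta_s$. Adding further representations of $C_{l''}$ to both sides, we make the $\alpha_s$ equal and nonzero. Restriction to $C_{l'}$ gives (E).

Our building blocks are mapping cylinders which join $C_l$ to a homogeneous algebra. Put $\Delta(R)=\lceil rR\rceil$ if $r<\infty$, and $\Delta=\Delta_B$ if $r=\infty$ (take $B=\Z$ if no $B$ is given). The data at stage $i$ are an index $l_i$, a bundle $E_i$ of rank $R_i$ over $Y_i=\prod_{j=2}^i\CP^{d_j}$, where $d_j=\Delta(R_j)$, an integer $n_i\geq2$, and a family
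\begin{equation}\label{split}
\psi_i:C_{l_i}\to\End(n_iE_i),\qquad\psi_i\cong\bigoplus_s\sigma_s\otimes V_s,
\end{equation}
with $\sigma_s$ admissible and $V_s$ bundles over $Y_i$. Define $A_i$ to be the algebra of pairs
\[
(c,f)\in C_{l_i}\oplus\mathrm{C}([0,1];\End(n_iE_i))
\]
such that $f(0)=\psi_i(c)$ and $f(1)\in\End(E_i)\otimes1_{n_i}$. This is a cell complex: attach to $C_{l_i}\oplus\End(E_i)$ the products of $[0,1]$ with the cells of $Y_i$. Set
\[
\gamma_i(c,f)=c,\qquad\eta_i^t(c,f)=f(t),\qquad\rho_i(c,f)\otimes1_{n_i}=f(1).
\]
Then $\gamma_i$ maps $A_i$ onto $C_{l_i}$, and $\eta_i^t$ is a path of families from $\psi_i\gamma_i$ to $n_i\rho_i$. To start, let $Y_1$ be a point, let $R_1=l_1=1$, and let $\psi_1$ be an admissible representation of some dimension $n_1\geq2$.

To obtain a simple limit we need to deform $\gamma_i$ so that it detects a given element, while hardly changing traces.

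\begin{step}{F}
Let $0\neq a\in A_i$ and $\delta>0$. There are $l>l_i$ and a path of unital $*$-homomorphisms $\lambda^u:A_i\to C_l$, $u\in[0,1]$, such that $\lambda^0=\gamma_i$, $\lambda^1(a)$ is full in $C_l$, $\ker\lambda^1\subseteq\ker\gamma_i$, and $\|\mu\lambda^1-\mu\gamma_i\|\leq\delta$ for all $\mu\in\T(C_l)$.
\end{step}

There is a representation $\omega$ of $A_i$ with $\omega(a)\neq0$ which either factors through $\gamma_i$ or is a fibre of some $\eta_i^t$. In both cases $\omega\simeq\omega_0\gamma_i$ for a representation $\omega_0$ of $C_{l_i}$. We claim that for large $l'$, the restriction to $C_{l_i}$ of every irreducible representation of $C_{l'}$ is homotopic to a representation containing $\omega_0$.

Let $\xi$ be an irreducible summand of $\omega_0$. Consider those closed cells of $C_{l_i}$ on which no $\mathrm{ev}_x$ contains $\xi$. By extension of pure states, $\xi$ does not factor through the restriction of $C_{l_i}$ to these cells. So some $c_\xi\neq0$ vanishes on all of them. A representation which is nonzero on $c_\xi$ has a summand $\mathrm{ev}_x$ with $x$ in one of the other cells, and by moving $x$ we deform it to a representation containing $\xi$. Choose $l_0$ so that all the $c_\xi$ are full in $C_{l_0}$. For large $l'$, every irreducible representation of $C_{l'}$ splits into at least $\dim\omega_0$ nonzero summands over $C_{l_0}$. Using a different one of these for each irreducible summand of $\omega_0$ proves the claim.

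Fix such an $l'$. Choose an open interval $O\subseteq(0,1)$ and a central positive contraction $g\in Z_{p_{l'},q_{l'}}$ which equals $1$ on $O$ and has trace less than $\delta/2$ in $\Z$. The product of $O$ with the last open cell of $P_{l'}$ gives an ideal $I\cong\mathrm{C}_0(\mathbb{R}^m,\M_k)$ of $C_{l'}$, with $m\geq1$, on which $g$ acts as a unit. Let $\kappa_z:C_{l'}\to\M_k$ be evaluation at $z\in\mathbb{R}^m$. By the claim, there is a path of representations $\beta_s:A_i\to\M_k$, $s\in[0,1]$, with $\beta_0=\kappa_0\gamma_i$ and $\beta_1(a)\neq0$. For $u\in[0,1]$ put
\[
\beta^u_z=\begin{cases}\beta_{u-|z|},&|z|\leq u,\\ \kappa_{\zeta_u(z)}\gamma_i,&|z|>u,\end{cases}
\qquad\text{where}\quad\zeta_u(z)=\min\{|z|,2(|z|-u)\}\frac{z}{|z|}.
\]
This is continuous in $(u,z)$, and equals $\kappa_z\gamma_i$ when $|z|\geq2u$. We may therefore define
\[
\lambda^u(x)=\gamma_i(x)+\big(z\mapsto\beta_z^u(x)-\kappa_z\gamma_i(x)\big)\in\gamma_i(x)+I .
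\]
The quotient map by $I$ and the $\kappa_z$ together separate the points of $C_{l'}$, and $\kappa_z\lambda^u=\beta^u_z$. Hence $\lambda^u$ is a path of unital $*$-homomorphisms. We have $\lambda^0=\gamma_i$ and $\kappa_0\lambda^1(a)\neq0$. Every $\kappa_z\gamma_i$ occurs among the $\beta^1_{z'}$, so $\ker\lambda^1\subseteq\ker\gamma_i$. Finally, choose $l>l'$ so that $\lambda^1(a)$ is full in $C_l$ and $\mu(g)<\delta/2$ for all $\mu\in\T(C_l)$. For such $\mu$,
\[
|\mu(\lambda^1(x)-\gamma_i(x))|=|\mu(g(\lambda^1(x)-\gamma_i(x)))|\leq\delta\|x\|,
\]
and (F) is proved.

\bigskip

We now pass from stage $i$ to stage $i+1$. Let $a_i\in A_i$ be a nonzero element, to be specified later. Apply (F) to $a_i$ and $\delta=2^{-i}$ to obtain $l_{i+1}$ and $\lambda_i^u:A_i\to C_{l_{i+1}}$, and write $\lambda_i=\lambda_i^1$. Apply (E) to the $\sigma_s$ of \eqref{split} to obtain $\nu$ and representations $\sigma_s^+,\sigma^-$ of $C_{l_{i+1}}$. Put
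\[
v=n_i\sum_s\operatorname{rank}V_s,\qquad\sigma=v\sigma^-,\qquad R_{i+1}=n_iR_i+(M+1)\dim\sigma,
\]
where $M$ is so large that
\begin{equation}\label{bulk}
n_iR_i+\dim\sigma\leq2^{-i-1}R_{i+1}.
\end{equation}
This determines $d=d_{i+1}=\Delta(R_{i+1})$ and the space $Y_{i+1}$. Let $L$ be the $q^{\mathrm{th}}$ tensor power of $H_{i+1}$, where $q=n_i\cdot d!$, and let $U=\theta\oplus(n_i-1)L$. In $\mathrm{K}^0(\CP^d)$ we have $[L]-1=\sum_{j=1}^d\binom{q}{j}([H_{i+1}]-1)^j$, and each coefficient $\binom qj=\frac qj\binom{q-1}{j-1}$ is divisible by $n_i$. Hence
\begin{equation}\label{div}
[U]\in n_i\mathrm{K}^0(Y_{i+1}).
\end{equation}

Put $p'=\dim Y_{i+1}$, $p=\nu p'$ and $n_{i+1}=pn_i$. The bundle $V=\bigoplus_sV_s\otimes U$ has rank $v$, and $n_{i+1}v-p'v\geq p'$. So $n_{i+1}vL\cong p'V\oplus Q$ for some bundle $Q$. Define a family of $C_{l_{i+1}}$ by
\[
\psi'=\bigoplus_s\big(\sigma_s^+\otimes p'(V_s\otimes U)\big)\oplus(\sigma^-\otimes Q).
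\]
By (E), its restriction to $C_{l_i}$ is homotopic, up to a unitary isomorphism of bundles, to the restriction of
\[
\bigoplus_s\big(\nu\sigma_s\otimes p'(V_s\otimes U)\big)\oplus\big(\sigma^-\otimes(p'V\oplus Q)\big)\cong p(\psi_i\otimes U)\oplus n_{i+1}(\sigma\otimes L).
\]
The last family acts on $n_{i+1}E'$, where $E'=(E_i\otimes U)\oplus(\dim\sigma)L$. We transport $\psi'$ to this bundle along the isomorphisms just mentioned. There is then a path $\chi^t:C_{l_i}\to\End(n_{i+1}E')$ with
\[
\chi^0=\psi'|_{C_{l_i}},\qquad\chi^1=p(\psi_i\otimes U)\oplus n_{i+1}(\sigma|_{C_{l_i}}\otimes L).
\]
Set
\[
E_{i+1}=E'\oplus M(\dim\sigma)L,\qquad\psi_{i+1}=\psi'\oplus n_{i+1}M(\sigma\otimes L).
\]
Then $\psi_{i+1}$ has the form \eqref{split}, and $A_{i+1}$ is defined.

For $u,t\in[0,1]$, consider the following family of $A_i$ on $n_{i+1}E'$:
\[
\Theta^{u,t}=\begin{cases}
\psi'\lambda_i^{(1-3t)u},&0\leq t\leq1/3,\\
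\chi^{3t-1}\gamma_i,&1/3\leq t\leq2/3,\\
p(\eta_i^{3t-2}\otimes U)\oplus n_{i+1}(\sigma\gamma_i\otimes L),&2/3\leq t\leq1.
\end{cases}
\]
The formulas agree at $t=1/3$ and at $t=2/3$. Define $\phi_i^u:A_i\to A_{i+1}$ by
\begin{equation}\label{phi}
\gamma_{i+1}\phi_i^u=\lambda_i^u,\qquad\eta_{i+1}^t\phi_i^u=\Theta^{u,t}\oplus n_{i+1}M(\sigma\lambda_i^u\otimes L).
\end{equation}
The boundary conditions hold: at $t=0$ the second family is $\psi_{i+1}\lambda_i^u$, and at $t=1$ it is the sum of $n_{i+1}$ copies of
\begin{equation}\label{rho}
\rho_{i+1}\phi_i^u=(\rho_i\otimes U)\oplus\big((\sigma\gamma_i\oplus M\sigma\lambda_i^u)\otimes L\big).
\end{equation}
Our connecting map is $\phi_i=\phi_i^1$. It is unital. It is also injective: if $\phi_i(x)=0$, then $\gamma_i(x)=0$ by (F), and $\eta_i^t(x)=0$ for all $t$ by the last formula for $\Theta^{1,t}$. Let $A=\lim(A_i,\phi_i)$, and regard the $A_i$ as subalgebras of $A$. By \eqref{rho}, condition \eqref{twist} holds.

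\bigskip

We check simplicity first. An irreducible representation of $A_{i+1}$ either factors through $\gamma_{i+1}$, or is a fibre of $\rho_{i+1}$ or of $\eta_{i+1}^t$ with $0<t<1$. In the first case its restriction to $A_i$ factors through $\lambda_i$. In the other cases the restriction contains a multiple of $\sigma\lambda_i$, which by \eqref{bulk} occupies a proportion at least $1-2^{-i-1}$ of the dimension. Since $\lambda_i(a_i)$ is full, $a_i$ is full in $A_{i+1}$. Each $A_i$ has a countable set of nonzero elements which meets every nonzero closed ideal, namely the elements $(x-1/2)_+$ with $x$ in a countable dense set of positive elements of norm one. Choose the $a_j$ by diagonal enumeration, so that every member of each of these sets is used at some stage. A nonzero closed ideal of $A$ meets some $A_i$ nontrivially, and so contains some $a_j$. Thus $A$ is simple. Assertions (i) and (iii) now follow from (C) and (D).

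Next we compute $\mathrm{K}$-theory. The ideal $J_i=\ker\gamma_i$ is an extension
\[
0\to\mathrm{C}_0(0,1)\otimes\End(n_iE_i)\to J_i\to\End(E_i)\to0,
\]
whose boundary map is, up to sign, multiplication by $n_i$ on $\mathrm{K}^0(Y_i)$. This group is torsion-free, and $\mathrm{K}^1(Y_i)=0$. So $\mathrm{K}_0(J_i)=0$ and $\mathrm{K}_1(J_i)=\mathrm{K}^0(Y_i)/n_i\mathrm{K}^0(Y_i)$, the latter being the image of $\mathrm{K}_1$ of the suspension. The map $\phi_i$ is homotopic to $\phi_i^0$, and $\gamma_{i+1}\phi_i^0=\gamma_i$, so $\phi_i^0(J_i)\subseteq J_{i+1}$. By \eqref{phi}, the restriction of $\phi_i^0$ to the suspension is, up to reparametrization, the suspension of the corner embedding $x\mapsto x\otimes1_{pU}$. This induces $\xi\mapsto p[U]\xi$ from $\mathrm{K}^0(Y_i)$ to $\mathrm{K}^0(Y_{i+1})$, and by \eqref{div} the image lies in $n_{i+1}\mathrm{K}^0(Y_{i+1})$. Hence $\phi_i^0$ induces the zero map $\mathrm{K}_*(J_i)\to\mathrm{K}_*(J_{i+1})$. Taking the direct limit of the six-term sequences of $J_i\to A_i\to C_{l_i}$, we see that the $\gamma_i$ induce an isomorphism $\mathrm{K}_*(A)\cong\mathrm{K}_*(C)$. It preserves the class of the unit.

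To compute traces, recall from (F) that
\begin{equation}\label{close}
\|\mu\gamma_{i+1}|_{A_i}-\mu\gamma_i\|\leq2^{-i}\qquad(\mu\in\T(C_{l_{i+1}})).
\end{equation}
So for $\mu\in\T(C)$ the traces $\mu\gamma_j$ converge on each $A_i$, uniformly in $\mu$. This gives a continuous affine map $\Phi:\T(C)\to\T(A)$ with
\begin{equation}\label{Phi}
\|\Phi(\mu)|_{A_i}-\mu\gamma_i\|\leq2^{1-i}.
\end{equation}
As $\gamma_i$ is onto $C_{l_i}$, this estimate shows that $\Phi$ is injective.

For surjectivity, use the description of the irreducible representations of $A_{i+1}$ given above. It shows that the restriction to $A_i$ of an extreme trace of $A_{i+1}$ is within $2^{-i}$ of $\mu\lambda_i$, and hence within $2^{1-i}$ of $\mu\gamma_i$, for some $\mu\in\T(C_{l_{i+1}})$. The traces with the latter property form a weak$^*$ closed convex set, so every trace of $A_{i+1}$ has it. Given $\tau\in\T(A)$, choose $\mu_i\in\T(C_{l_{i+1}})$ with $\|\tau|_{A_i}-\mu_i\gamma_i\|\leq2^{1-i}$. By \eqref{close}, $\|(\mu_{i+1}-\mu_i)|_{C_{l_i}}\|\leq2^{2-i}$. So the $\mu_i$ converge to some $\mu\in\T(C)$ with $\|(\mu-\mu_i)|_{C_{l_i}}\|\leq2^{3-i}$, and $\Phi(\mu)=\tau$.

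If $x$ is a projection over $A_i$, then $\mu\gamma_j(x)$ does not depend on $j\geq i$, because $\gamma_{j+1}|_{A_j}=\lambda_j$ is homotopic to $\gamma_j$. Thus $\Phi$ is compatible with the pairings. The algebra $A\otimes\Z$ is classifiable, and has the same $\mathrm{K}$-groups, unit class, traces and pairing as $A$. By classification, $A\otimes\Z\cong C$.

We come to the ranks and the radius of comparison. Suppose that $r<\infty$. By \eqref{bulk} we have $R_i/R_{i+1}\to0$, and so $\dim Y_i/R_i\to2r$. The largest ratio $m/k$ of dimension to size among the cells of $A_i$ therefore tends to $2r$. The radius of comparison of a cell complex is at most half of this ratio (\cite[Theorem 5.1]{toms}), and $\rc(A)\leq\liminf\rc(A_i)$ (\cite[Section 3.2]{brttw}). Hence $\rc(A)\leq r$.

If $r<1$, then $m<2k$ for all cells of $A_i$ when $i$ is large. The pairs of $k\times k$ matrices with a nonzero common kernel form a real algebraic set of codimension $2k+2$; among self-adjoint pairs the codimension is $2k$. By general position, one cell at a time, every pair in $A_i$ can be approximated by a pair $(x_1,x_2)$ with $x_1^*x_1+x_2^*x_2$ invertible, and self-adjoint pairs by self-adjoint ones. So $A$ has stable rank at most two and real rank at most one. Since $A$ does not contain $\Z$, equality holds in both by the theorems of \cite{fu} and \cite{er} quoted at the outset. This proves (ii).

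For the lower bound on $\rc(A)$, allow $r=\infty$ again and let $0<s<s'<r$. For large $l$ and $N$, there is a positive $c\in\M_N(Z_{p_l,q_l})$ whose normalized rank lies in $(s,s')$ at every point. (Choose projections of such ranks at the two endpoints, rotate the smaller under the larger, and then interpolate linearly.) For large $i$ put
\[
a=(0,\ t\mapsto t1)\in A_i,\qquad b=(c,\ t\mapsto(1-t)\psi_i(c))\in\M_N(A_i).
\]
Then $\rho_i(a)=1$ and $\rho_i(b)=0$. The normalized rank of $b$ is at most $s'$ in every representation of $A_i$, so $w_j\leq s'R_j\leq d_j$ for $j>i$. By (A), with $X$ a point and $F=\theta$, we have $a\not\precsim b$. On the other hand, \eqref{Phi} gives $d_\tau(a)\leq2^{1-i}$ and $d_\tau(b)\geq s-N2^{1-i}$ for all $\tau\in\T(A)$. Letting $i\to\infty$ and then $s\to r$, we obtain $\rc(A)=r$.

Only the AH variant is left, and for this Villadsen's construction suffices. Let $Y_1$ be a point, $R_1=1$, $R_{i+1}=(2^i+1)R_i$ and $d_j=\Delta(R_j)$. Put $A_i=\End(E_i)$ and $\rho_i=\mathrm{id}$, where
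\[
E_{i+1}=E_i\oplus2^iR_iH_{i+1},\qquad\phi_i=\mathrm{id}\oplus(2^i\mathrm{ev}_{y_i}\otimes H_{i+1}).
\]
Here the $a_i$ are enumerated as before, and $y_i\in Y_i$ is chosen with $a_i(y_i)\neq0$. The limit is simple and satisfies \eqref{twist}. Any two traces of $A_{i+1}$ agree on $A_i$ to within $2^{1-i}$, so it has a unique trace $\tau$. The proofs of (i), (ii), (iii) and of $\rc(A)\leq r$ apply unchanged. For the lower bound, take $i$ large and a point $y\in Y_i$ which is not an atom of the measure induced by $\tau$. Let $a\in\mathrm{C}(Y_i)_+$ be nonzero at $y$ and have support of small measure. Let $b$ be a projection over $A_i$ of normalized rank in $(s,s')$, multiplied by a nonnegative function which vanishes exactly at $y$. Then $d_\tau(b)>s$, $w_i=0$ and $w_j\leq s'R_j\leq d_j$ for $j>i$. So (A) gives $a\not\precsim b$, and again $\rc(A)=r$. This completes the proof of the theorem.

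\end{document}
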